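# DE SITTER SPACE, HANDLES, AND ARBITRARY SPATIAL TOPOLOGY

Claude

*Autonomous unpublished manuscript*

**Abstract**

Morrow-Jones and Witt, and after them Bengtsson and Holst, constructed locally de Sitter spacetimes on connected sums of certain model geometries. We remove the restriction on the summands. Every closed three-manifold becomes conformally flat, and hence a Cauchy surface of a future complete locally de Sitter spacetime, once enough handles $\mathbf S^2\times\mathbf S^1$ are attached to it. We deduce that every closed three-manifold which is not aspherical has a finite cover with the same property. The spacetimes with handles can be chosen so that their universal covers do not embed in de Sitter space.

## 1. INTRODUCTION.

In "De Sitter space and spatial topology" Bengtsson and Holst [1] took up a question of Morrow-Jones and Witt [2]: which three-manifolds carry initial data that evolve, under

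$$R_{\alpha\beta}=\lambda g_{\alpha\beta}\ ,\qquad \lambda>0\ ,\tag{1}$$

into a spacetime locally isometric to de Sitter space? These papers, and later ref. [3], treat the quotients of $\mathbf H^3$, $\mathbf E^3$, $\mathbf S^3$ and $\mathbf S^2\times\mathbf E$ together with their connected sums. Ref. [1] also brings in $\mathbf H^2\times\mathbf E$. This leaves out three of Thurston's eight geometries, and all manifolds that have to be cut along tori before they become geometric.

More is known in another language. Scannell [4] proved that a closed manifold is a spatial slice of a locally de Sitter spacetime precisely when it admits a conformally flat metric. Connected sums of conformally flat manifolds are conformally flat [5]. Closed manifolds with Nil or Sol geometry never are, by a theorem of Goldman [6], so some alteration of a given topology must be allowed. Two kinds have been studied.

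The first is to pass to a finite cover. Kapovich [7] showed that this works for Haken manifolds with non-solvable fundamental group, provided that no hyperbolic piece of the torus decomposition is adjacent to a hyperbolic or Euclidean piece. The second is to add a summand. Hwang [8] showed that for a closed orientable $M$ there is an $N$, which can be taken to be a connected sum of Haken manifolds, such that $M\# N$ is conformally flat. Kapovich [9] proved a four dimensional counterpart. These are the closest results known to us.

We will show that ordinary wormholes are enough. Let $M_k$ denote the connected sum of $M$ with $k$ copies of $\mathbf S^2\times \mathbf S^1$, which we call handles. Our results are the following.

**A.** *Let $M$ be any closed connected three-manifold, orientable or not. For all sufficiently large $k$ the manifold $M_k$ is conformally flat, and is a Cauchy surface of a locally de Sitter spacetime whose causal geodesics are complete to the future.*

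**B.** *For all sufficiently large $k$ this spacetime can be chosen so that its universal cover cannot be embedded in de Sitter space. This holds even for $M=\mathbf S^3$.*

**C.** *Every closed connected three-manifold that is not aspherical, in particular every non-trivial connected sum, has a finite cover that is conformally flat and hence is such a Cauchy surface.*

Result A replaces the Haken summands in Hwang's theorem by handles, so that the fundamental group changes only by a free group. By Goldman's theorem the handles cannot be dispensed with in general. Result C makes no assumption on the summands, which may be Nil or Sol manifolds or contain adjacent hyperbolic pieces.

Like the authors of refs. [8, 9], we immerse $M$ minus a ball and then repair the damage using reflections in spheres. The local move that we use is a variant of the wrinkles of Eliashberg and Mishachev [10], and our necklaces of spheres are of the kind used in refs. [7, 11]. The new ingredient is a piece which is topologically a sum of handles and can repair arbitrarily many defects, while creating only a fixed number itself.

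Section 2 turns conformally flat spaces into spacetimes. In section 3 we fill an arbitrary immersed sphere, leaving holes of a special kind, and in section 4 we build the piece that closes such holes. Results A and B are proved in section 5, result C is proved in section 6, and section 7 contains our conclusions.

## 2. FROM CONFORMALLY FLAT SPACES TO SPACETIMES.

The material in this section is known [4, 12], but the derivation is short. Set $\lambda=3$, so that de Sitter space is the hyperboloid $X\cdot X=1$ in five dimensional Minkowski space. Its future infinity is the sphere $\mathbf S^3$ of future null rays, on which the Lorentz group acts by Möbius transformations.

A *Möbius structure* on a three-manifold is an atlas of charts in $\mathbf S^3$ whose transition maps are Möbius transformations. By Liouville's theorem this is the same as a conformal class of conformally flat metrics. On the universal cover the charts combine into an immersion in $\mathbf S^3$, the developing map.

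Choose a metric $g$ in the conformal class. The developing map then has a unique lift $\xi$ to the future light cone with $d\xi\cdot d\xi=g$. Let $\nu$ be the null vector defined by $\nu\cdot\xi=1$ and $\nu\cdot d\xi=0$. Since $d\nu$ is orthogonal to both $\xi$ and $\nu$, we have $d\nu=d\xi\circ A$ for a symmetric tensor $A$. The Gauss equation identifies $A$ as the Schouten tensor of $g$. Now put

$$X=e^t\xi+\tfrac12 e^{-t}\nu\ .\tag{2}$$

Then $X\cdot X=1$, and the induced metric is

$$ds^2=-dt^2+h_t\ ,\qquad h_t=g(B\,\cdot\,,B\,\cdot\,)\ ,\qquad B=e^t+\tfrac12e^{-t}A\ .\tag{3}$$

This expression descends from the universal cover, and it is locally de Sitter wherever $B$ is invertible.

Suppose that $g$ is complete and $A$ is bounded, as is automatic on a closed manifold. Restrict $t$ by $e^{2t}>\sup\|A\|$. The eigenvalues of $B$ then exceed $e^t/2$ and increase with $t$. A causal curve covers a finite $g$-distance in a finite interval of $t$, so the slices of constant $t$ are complete Cauchy surfaces. Along a future directed causal geodesic

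$$t''=-\tfrac12(\partial_th_t)(x',x')\le0\ ,\qquad h_t(x',x')\le t'^2\ .\tag{4}$$

The velocity therefore stays bounded, and the geodesic is complete to the future.

Suppose next that the developing map is not injective. With $\tau=e^{-t}$, the projective point $[\,\xi+\tau^2\nu/2:\tau\,]$ extends (2) to a local diffeomorphism up to future infinity, where it equals the developing map. Two points with the same image at $\tau=0$ have disjoint neighbourhoods whose images overlap for $\tau>0$. Any isometric embedding in de Sitter space would agree with (2) up to an isometry. Hence the universal cover of the spacetime admits no such embedding.

From now on it is enough to construct Möbius structures.

## 3. MOVING A SPHERE BACKWARDS.

In this section and the next, manifolds are oriented and charts preserve orientation. Boundaries are allowed, with charts smooth up to the boundary.

By an *immersed sphere* we mean an immersion $f$ of the oriented two-sphere in $\mathbf S^3$, up to orientation preserving reparametrization. Locally it has a positive and a negative side. A boundary sphere of a Möbius manifold has a simply connected collar, so it develops to an immersed sphere. Two boundary spheres that develop to the same $f$, with their manifolds on opposite sides, can be glued together, since at each point two half charts combine into one chart.

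Let $\Gamma$ be a smooth unknotted curve in $\mathbf S^3$. The cyclic covers of $\mathbf S^3\setminus\Gamma$ inherit Möbius structures. (For a round circle the infinite cyclic cover is conformal to $\mathbf H^2\times\mathbf E$, the unwrapped geometry of ref. [1].) We define a *coil* to be a smoothly embedded closed ball $W$ in the threefold cyclic cover, for some $\Gamma$.

A boundary sphere of a Möbius manifold is a *hole of type $W$* if it has a collar isomorphic to a collar of $\partial W$ in $W$. If another Möbius manifold contains a copy of $W$ in its interior, we can delete the interior of that copy and glue what remains into the hole.

**Lemma 1.** *For every immersed sphere $f$ there is a Möbius structure on a ball with finitely many balls removed, such that the outer boundary develops to $f$, the manifold lies on its positive side, and every other boundary sphere is a hole of the type of some coil.*

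To prove this, write $f\to f'$ if there is a Möbius structure on a three-sphere with finitely many balls removed, with a developing map such that:

- one boundary sphere develops to $f$, with the manifold on its positive side;
- another develops to $f'$, with the manifold on its negative side;
- all the remaining ones are holes of coil type.

The relation is transitive, by gluing. We will show that it always holds.

Extend $f$ to an orientation preserving immersion $e$ of $\mathbf S^2\times(-1,1)$, with $e(x,0)=f(x)$ and the second coordinate increasing towards the positive side. Taking this collar thin, we can cover $\mathbf S^2$ by open discs $O_1,\dots,O_m$ such that $e$ embeds each $O_j\times(-1,1)$. For a function $h$ on the sphere put $f_h(x)=e(x,h(x))$. If $h<h'$ everywhere, the region between the two graphs shows that $f_h\to f_{h'}$, with no holes. The problem is to move the other way. We claim that $f_\epsilon\to f_{-\epsilon}$ for $\epsilon=1/10$.

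Let $\chi_j$ be a partition of unity with compact supports in the $O_j$. Set $\delta=\epsilon/m$ and

$$h_j=\epsilon+j\delta-3\epsilon(\chi_1+\dots+\chi_j)\ .\tag{5}$$

Then $h_0=\epsilon$ and $h_m=-\epsilon$, so it suffices to show that $f_{h_{j-1}}\to f_{h_j}$.

Choose a smooth function $b(s)$ with values in $[0,1]$. It is to vanish outside $[\delta/3,2\delta]$, to equal one on $[2\delta/3,\delta]$, and to be non-increasing for $s\ge\delta$. On the collar use the height $s$ above the graph of $h_{j-1}$ as a coordinate, and define

$$\Phi(x,s)=\big(x,\ s-3\epsilon\,\chi_j(x)\,b(s)\big)\ .\tag{6}$$

This maps the collar into itself. The map $e\circ\Phi$ takes the two boundaries of the layer $0\le s\le\delta$ to $f_{h_{j-1}}$ and $f_{h_j}$.

Identify $O_j$ with $\mathbf R^2$ so that the support of $\chi_j$ lies in $|x|<1$. Outside the set $\{|x|\le1,\ \delta/3\le s\le2\delta/3\}$ the map $\Phi$ is an orientation preserving immersion. That set lies in the interior of the ellipsoid

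$$U:\qquad \frac{|x|^2}{4}+\frac{9}{\delta^2}\Big(s-\frac\delta2\Big)^2\le1\ ,\tag{7}$$

which in turn lies inside the layer. So $e\circ\Phi$ gives a Möbius structure to the layer with the interior of $U$ removed. We must check that $\partial U$ is a hole of coil type.

Use $e$ to regard $O_j\times(-1,1)$ as a subset of $\mathbf S^3$. There $\Phi$ differs from the identity only on a compact set, so it extends by the identity to all of $\mathbf S^3$. Let $W$ be the ball $\mathbf S^3\setminus\operatorname{int}U$, with the Möbius structure pulled back by $\Phi$. Near $\partial U$ this is the same structure as on the layer. It remains to see that $W$ is a coil.

Let $\Gamma$ be the unknotted circle $|x|=1$, $s=\delta/2$. The map $\Phi$ preserves the vertical lines of constant $x$, and is the identity on those with $|x|=1$. Hence $\Phi^{-1}(\Gamma)=\Gamma$, and $\Phi(W)$ misses $\Gamma$. Since $W$ is simply connected, $\Phi|_W$ lifts to the threefold cover of $\mathbf S^3\setminus\Gamma$.

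Suppose that $\Phi(p)=\Phi(q)$ for two distinct points of $W$. They must lie on the same vertical line, with $|x|<1$. Since $\Phi$ is increasing on each of the two parts of this line outside $U$, one point lies below $U$ and the other above. Join them by a path $\alpha$ in $W$. Together with the vertical segment, $\alpha$ forms a loop that crosses the flat disc spanned by $\Gamma$ exactly once, so this loop has linking number $\pm1$ with $\Gamma$.

Scaling $\chi_j$ to zero deforms $\Phi$ to the identity without moving any point across $\Gamma$. The image of the loop therefore also has linking number $\pm1$. The image of the segment is a closed curve within one vertical line, and contributes nothing. So the closed curve $\Phi(\alpha)$ links $\Gamma$ once, and $p$ and $q$ lift to different sheets. The lift is an embedding, $W$ is a coil, and our claim follows.

Any immersed sphere sufficiently $C^1$-close to $f$ has the form $f_h$ with $|h|<\epsilon$. For two such spheres $f'$ and $f''$ we get

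$$f'\to f_\epsilon\to f_{-\epsilon}\to f''\ .\tag{8}$$

By compactness the relation then holds between the ends of any regular homotopy. Smale's theorem [13] says that all immersions of the two-sphere in $\mathbf R^3$, and hence in $\mathbf S^3$, are regularly homotopic. Thus $f\to f'$ with $f'$ a round sphere. Capping $f'$ with the round ball on its positive side proves Lemma 1.

## 4. A RESERVOIR OF COILS.

To close the holes we need manifolds of simple topology that contain coils.

**Lemma 2.** *There is one fixed immersed sphere $f_*$ with the following property. For every coil $W$ and every integer $m\geq 1$ there is a Möbius manifold $Q$, diffeomorphic to a connected sum of handles with one ball removed, whose interior contains $m$ disjoint copies of $W$. The boundary of $Q$ develops to $f_*$, with $Q$ on the negative side.*

What matters is that $f_*$ depends on neither $W$ nor $m$. We construct it first. In $\mathbf R^3=\mathbf C\times\mathbf R$ consider the solid torus

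$$T_0:\qquad (|\zeta|-2)^2+z^2\le1\ ,\tag{9}$$

and its outer equator $\ell_0$, given by $|\zeta|=3$, $z=0$. Let $T$ be the connected threefold cover of $T_0$. The preimage of $\ell_0$ is a simple closed curve $\ell$ on $\partial T$.

Although $\ell$ runs three times around a circle, it bounds an immersed disc, namely a piece of Enneper's surface flattened at the edge. For complex $\omega$ with $|\omega|\le1$ set

$$\Delta(\omega)=3\big(\omega^3-3a^2\kappa\,\bar\omega\ ,\ 3a\kappa\operatorname{Re}\omega^2\big)\ .\tag{10}$$

Here $a>0$ is small, and $\kappa(|\omega|)$ is a cutoff equal to one for $|\omega|\le1/3$ and to zero for $|\omega|\ge2/3$.

On $|\omega|\ge1/3$ the map is $C^1$-close to $(3\omega^3,0)$, so it is an immersion there. Where $\kappa=1$, the derivative of the first component in a direction $v\ne0$ vanishes only if $\omega^2v=a^2\bar v$. This forces $|\omega|=a$ and makes $\omega v$ real and non-zero. But then the derivative $18a\operatorname{Re}(\omega v)$ of the second component does not vanish. So $\Delta$ is an immersion. Near its edge it is the horizontal annulus in $T$ that ends on $\ell$.

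Take an abstract solid torus $V$ and identify a collar of its boundary with a collar of $\partial T$ in $T$, in such a way that $\ell$ bounds a meridian disc of $V$. The collar is already immersed in $\mathbf R^3$. Immerse the meridian disc by $\Delta$, and thicken it using a normal vector field. The result is an immersion of a regular neighbourhood $K$ of the union of $\partial V$ and the disc.

This $K$ is $V$ with one ball removed. It is a Möbius manifold that agrees with $T$ near its torus boundary. Its other boundary is a sphere, whose image we call $f_*$, oriented so that $K$ lies on the negative side.

Now let $W$ be a coil, with unknot $\Gamma$, which we may assume to lie in $\mathbf R^3$. Place a small similar copy $T_1$ of $T_0$ around $\Gamma$, with its centre on $\Gamma$ and its axis tangent to $\Gamma$. Then $\Gamma$ and the core of $T_1$ form a Hopf link.

For a large even $n$, inscribe in $\Gamma$ an equilateral $n$-gon with side $d$. (Step along the curve with chords of length $d$, and adjust $d$ by the intermediate value theorem.) Put a ball of radius $d/\sqrt2$ at each vertex. Neighbouring spheres meet at right angles. When $n$ is large, balls that are not neighbours have centres at a distance of at least $(2-o(1))d$, and are disjoint. The balls then form a necklace, a thin solid torus with core $\Gamma$. It avoids $T_1$ and the image of $W$, since these are compact sets disjoint from $\Gamma$.

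Let $P$ be the closure of the complement of the necklace in $\mathbf S^3$. Its boundary consists of $n$ spherical annuli, which meet at right angles along meridians of $\Gamma$. The space $P\setminus\operatorname{int}T_1$ is the exterior of a Hopf link, that is a torus times an interval, and in it these meridians are parallel to the outer equator of $T_1$. We can therefore write

$$P=\Pi\times\mathbf S^1\ ,\tag{11}$$

where $\Pi$ is an $n$-gon, the annuli lie over its edges, $T_1$ lies over an interior disc, and the outer equator of $T_1$ is a fibre.

Every fibre links $\Gamma$ once. The preimage $\tilde P$ of $P$ in the threefold cover of $\mathbf S^3\setminus\Gamma$ is therefore again $\Pi\times\mathbf S^1$. Its interior contains $W$. It also contains a copy of $T$, lying over a disc, with $\ell$ as a fibre.

Colour the faces of $\tilde P$ alternately black and white. Double $\tilde P$ along the black faces, and double the result along its boundary. The Möbius structure extends across each face by inversion in the corresponding sphere. It extends across each corner too, since four right angles fit together and inversions in orthogonal spheres commute.

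We obtain a closed Möbius manifold $S\times\mathbf S^1$, where $S$ is an orientable surface made from four $n$-gons. Its Euler characteristic is $4-n<0$, so it has connected covers $S'$ of any degree. Choose the degree to be at least $m+1$. Then $S'\times\mathbf S^1$ contains $m+1$ disjoint copies of the interior of $\tilde P$, with the correct orientation. We keep a copy of $W$ in each of the first $m$. In the last we remove $T$ and put $K$ in its place. Call the result $Q$.

Only the topology remains to be checked. Let $S_0$ be $S'$ with an open disc removed. Since the meridian of $V$ is a fibre, $Q$ is obtained by removing a ball from

$$(S_0\times\mathbf S^1)\cup(\partial S_0\times D^2)=\partial(S_0\times D^2)\ .\tag{12}$$

The manifold $S_0\times D^2$ is an orientable four-ball with one-handles attached. Its boundary is a connected sum of copies of $\mathbf S^2\times\mathbf S^1$. This proves Lemma 2.

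## 5. SPACES WITH MANY HANDLES.

The boundary of a reservoir must itself be filled, and this creates new holes. But their number and types do not depend on the capacity of the reservoir, so the process can be made to close.

**Lemma 3.** *Every immersed sphere $f$ bounds, on its positive side, a Möbius manifold diffeomorphic to a connected sum of handles with one ball removed.*

Apply Lemma 1 to $f$, obtaining a manifold $Y$ with holes of types $W_1,\dots,W_p$. Apply it also to $f_*$, obtaining $Y_*$ with holes of types $W'_1,\dots,W'_q$. Then use Lemma 2 to make $p+q$ reservoirs. For each $i$ we take one containing a single copy of $W_i$, and for each $j$ one containing $p+q$ copies of $W'_j$. Glue a copy of $Y_*$ to the boundary of every reservoir.

In $Y$ and the $p+q$ copies of $Y_*$ there is altogether one hole for each $W_i$, and there are $p+q$ holes for each $W'_j$. This is exactly the supply of coils. Delete the interiors of the coils, and glue each of the resulting boundaries to a hole of the same type. The only boundary left is the one that develops to $f$.

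All the pieces are connected sums of handles with balls removed. They have been glued along spheres, respecting orientations, so the component containing $Y$ is again of that kind. This proves Lemma 3.

We also need a Möbius structure on the rest of space. The theorem of Hirsch and Phillips [14] says that a fibrewise isomorphism from the tangent bundle of a non-compact connected manifold to the tangent bundle of another manifold is homotopic, through such maps, to the differential of an immersion.

Let $M'$ be a non-compact connected three-manifold, with orientation line bundle $\mathcal L$. Since $M'$ has the homotopy type of a two-complex, $\mathcal L$ is pulled back from the tautological line bundle on $\mathbf{RP}^2$. The bundle $TM'\otimes\mathcal L$ is orientable, and

$$w_2(TM'\otimes\mathcal L)=w_2(M')+w_1(M')^2=0\tag{13}$$

by Wu's relation for three-manifolds. So this bundle is trivial, and $TM'\cong\mathcal L\oplus\mathcal L\oplus\mathcal L$. The flat manifold $(\mathbf R^3\setminus\{0\})/\pm1$ retracts to $\mathbf{RP}^2$, and its tangent bundle is the sum of three tautological line bundles. Hence $M'$ can be immersed in it, and inherits a Möbius structure.

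Now let $M$ be closed, and take $M'$ to be $M$ minus a point. Remove an open ball around that point. The boundary develops to an immersed sphere, which Lemma 3 fills from the other side. The result is a Möbius structure on $M_k$ for some $k$. Further handles can be added by conformal connected sum [5]. Together with section 2 this proves A.

For B, take an immersed sphere with a double point and fill it on both sides by Lemma 3. This gives a Möbius structure on a connected sum of handles, containing an embedded sphere on which the developing map is not injective. Form the connected sum with the structure on $M_k$, away from this sphere. The developing map is still not injective, and B follows from section 2.

We remark that non-compact spaces need no handles at all, as a combination of known results shows. Each of them has a Möbius structure by the immersion above, and every conformal class contains a complete metric of bounded curvature [15]. So section 2 applies.

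## 6. WHEN A FINITE COVER IS ENOUGH.

Let $k(M)$ be the least $k$ for which $M_k$ has a Möbius structure. Finite covers of a connected sum acquire handles of their own, in a number proportional to the degree. To prove C we must show that the summands need fewer than this.

**Lemma 4.** *Every closed oriented prime three-manifold other than $\mathbf S^3$ has a connected finite cover $\tilde M$, of degree $D$, with $k(\tilde M)+1\le D/2$.*

Let us first deduce C. If $M$ is not aspherical, then by geometrization and the sphere theorem [16] it has a finite cover which is $\mathbf S^3$, or $\mathbf S^2\times\mathbf S^1$, or an oriented connected sum of $r\ge2$ non-trivial primes. Only the last case needs discussion.

Arrange the summands in a chain, joined along $r-1$ spheres. For each summand take the cover in Lemma 4, of degree $D_i$ and needing $k_i$ handles. Take enough copies of these covers, suitably punctured, that all summands are covered with the same total degree. Match the lifts of the spheres and pass to a component, of degree $D$ say. It is made from $\sum D/D_i$ pieces joined along $(r-1)D$ spheres. It is therefore their connected sum with $H$ extra handles, where

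$$H=(r-1)D-\sum_i\frac{D}{D_i}+1\ >\ \sum_i\frac{D}{D_i}\,k_i\ .\tag{14}$$

The inequality holds because $\sum(k_i+1)/D_i\le r/2\le r-1$. Every piece can thus be given the handles it needs, and a conformal connected sum completes the proof of C.

For Lemma 4 we need a version of A with boundary conditions. Let $Z$ be compact, connected and oriented, with non-empty boundary. By *boundary data* we mean a representation $\rho:\pi_1Z\to SL(2,\mathbf C)$ together with an orientation preserving, $\rho$-equivariant immersion into $\mathbf H^3$, defined on the preimage of a collar of $\partial Z$ in the universal cover. We regard $\mathbf H^3$ as a ball in $\mathbf S^3$, so the collar gets a Möbius structure.

The oriented frame bundle of $\mathbf H^3$ is $PSL(2,\mathbf C)$. Pulling back its double cover $SL(2,\mathbf C)$ and dividing by $\rho$ gives a spin structure on the collar. We call the data *admissible* if this spin structure extends over $Z$.

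**Lemma 5.** *The Möbius structure defined near $\partial Z$ by admissible data extends over $Z$ with finitely many handles attached. For a sequence of admissible data converging smoothly to some boundary data, the number of handles can be kept bounded.*

Build $Z$ from the collar by attaching thickened arcs, thickened discs, and a single ball. The equivariant immersion extends over the arcs. By inserting a full twist where necessary, we make it induce a chosen extension of the spin structure there. By the Smale-Hirsch theorem [13, 14], the only obstruction to immersing a disc with prescribed behaviour along its edge lies in $\pi_1SO(3)=\mathbf Z_2$. It vanishes because the spin structure extends over the disc. The immersion is now defined outside the last ball, and Lemma 3 fills the remaining sphere.

For a convergent sequence the limit is admissible, since spin structures form a discrete set. Perform the construction for the limit, and call the last sphere $f$. We then perturb as in the Ehresmann-Thurston principle [17]. Equivariant maps are sections of flat $\mathbf H^3$-bundles, and far along the sequence these bundles can be identified with the limiting one so that the connections converge. The limiting section then gives equivariant maps for the nearby representations. In the collar we join them to the prescribed ones along geodesics, using a cutoff function.

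The resulting maps converge in $C^1$, so they are eventually immersions. In the notation of section 3, their last spheres eventually have the form $f_h$ with $h<\epsilon$. Each of these is joined to $f_\epsilon$ by a product region, and a single filling of $f_\epsilon$ serves them all. This proves Lemma 5.

We turn to the proof of Lemma 4. Spherical manifolds, hyperbolic manifolds and $\mathbf S^2\times\mathbf S^1$ have covers of degree at least two with $k=0$. A torus bundle over the circle covers itself with degree $n^2$ for every $n$, by unwrapping the fibre, so here the lemma follows from A.

By geometrization [16], any prime manifold not finitely covered by one of these has a finite cover that can be cut along tori into two kinds of pieces. These are cusped hyperbolic manifolds of finite volume, and products $F\times\mathbf S^1$, where $F$ is an orientable surface with boundary and $\chi(F)<0$. (A circle bundle over a closed hyperbolic surface is cut along a vertical torus.) We may assume that $M$ itself has this form, and we fix a spin structure $\sigma$ on it. For large primes $n$ we will find covers, of degree $D\ge n^2$, with

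$$k(\tilde M)\le CD/n\ ,\tag{15}$$

where $C$ does not depend on $n$. This is enough.

*The covers.* Hempel [18] showed that, for all but finitely many primes $n$, a cusped hyperbolic piece has a finite cover in which every boundary torus corresponds to the subgroup $n\mathbf Z^2\subset\mathbf Z^2$.

A product piece has such a cover too. Cap the $b$ boundary circles of $F$ by discs with cone points of order $n$, and take a surface covering the resulting hyperbolic orbifold. This gives a cover $\tilde F$ of $F$, of some degree $q$, in which every boundary circle is unwrapped $n$ times. Unwrap the fibre $n$ times as well. Suitable numbers of copies of all these covers fit together along their boundaries, and we let $\tilde M$ be a component, of degree $D$. The gluing matrices are the same as in $M$.

The surface $\tilde F$ has $qb/n$ boundary circles and Euler characteristic at most $-q$. For large $n$ its genus therefore exceeds its number of boundary circles. So we can cut it into two-holed tori, one along each boundary circle, and pairs of pants.

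The products of these surfaces with the fibre will be called *blocks*. We also insert a block $\mathbf T^2\times[0,1]$ at each torus that has hyperbolic pieces on both sides. There are at most $D|\chi(F)|/n$ blocks over a product piece, and $D/n^2$ over a torus. To prove (15) it suffices to give the hyperbolic pieces Möbius structures such that each block can be filled with a bounded number of handles. (Related uses of such covers, to make Seifert pieces negligible and to match representations, appear in refs. [19, 20].)

*The hyperbolic pieces.* We use Thurston's deformation theory [17, 21]. Choose a basis $\alpha,\beta$ for the fundamental group of each cusp. The complete structure lies in a family of hyperbolic structures with one small complex parameter $u$ for each cusp, the complex length of $\alpha$. The complex length of $\beta$ is $v=\tau u$. Here $\tau$ is holomorphic in all the parameters, and its value $\tau_0$ at the origin is the shape of the cusp, which is not real.

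Let $L:\mathbf R^2\to\mathbf C$ be the real linear map with $L(\alpha)=u$ and $L(\beta)=v$, and put $G(z)=\operatorname{diag}(e^{z/2},e^{-z/2})$. When $u\neq0$ the end of the manifold develops as

$$(x,r)\ \mapsto\ G(L(x))\,c(r)\ ,\qquad 0<r\le R\ .\tag{16}$$

Here $c(r)$ is a unit speed geodesic leaving the axis of $G$ at a right angle, and $R\to\infty$ as the parameters go to zero. We cut the piece off at $r=1$, and use $1/2\le r\le1$ as a collar for the adjacent block.

The spin structure $\sigma$ selects a lift of the holonomy to $SL(2,\mathbf C)$, varying continuously with the parameters. On a cusp it takes the form

$$\gamma\ \mapsto\ s(\gamma)\,G(L(\gamma))\ ,\qquad s(\gamma)=\pm1\ .\tag{17}$$

At the complete structure, $s(\gamma)$ records whether the translation invariant framing along $\gamma$ lifts to a closed loop in $\sigma$. Hence $s$ depends only on the restriction of $\sigma$ to the torus, and is the same from both sides.

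We now choose the parameters. At a torus adjacent to a product piece, let $\alpha$ be the fibre. Set $u=4\pi i/n$ if $s(\alpha)=1$, and $u=2\pi i/n$ if $s(\alpha)=-1$. Since $n$ is odd, $\alpha^n$ has trivial holonomy in both cases. At a torus with hyperbolic pieces on both sides, use the same basis on the two sides and demand that

$$u-u'=\frac{4\pi i}{n}\ ,\qquad v-v'=0\ .\tag{18}$$

The two holonomies (17) then agree on $n\mathbf Z^2$.

The two sides induce opposite orientations on the torus, so $\tau_0$ and $\tau_0'$ have imaginary parts of opposite sign. In particular they differ, and the linearization of the whole system at the origin is invertible. For large $n$ the inverse function theorem provides a solution of order $1/n$. At the tori where (18) was imposed it obeys

$$nu\ \to\ \frac{4\pi i\,\tau_0'}{\tau_0'-\tau_0}\ ,\qquad nu'\ \to\ \frac{4\pi i\,\tau_0}{\tau_0'-\tau_0}\ .\tag{19}$$

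At every cusp, then, $nu$ has a non-zero limit and $nL$ converges to a real linear isomorphism. Passing to $\tilde M$ replaces $L$ by $nL$ in (16) and (17). The boundary collars of the hyperbolic pieces of $\tilde M$ therefore converge as $n\to\infty$.

*The blocks.* On a block $\mathbf T^2\times[0,1]$ we let $\rho$ be the common holonomy of its two sides.

Next consider a two-holed torus times a circle, adjacent to a hyperbolic piece. The fibre has trivial holonomy. The outer boundary curve has holonomy $G(z_n)$, where the sign has been absorbed and $z_n$ can be chosen to converge. We have

$$G(z_n)=G(z_n/2)\,J\,G(z_n/2)^{-1}J^{-1}\ ,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}.\tag{20}$$

We define $\rho$ by sending the two standard generators of the genus one part to $G(z_n/2)$ and $J$. The fibre and the inner boundary curve are sent to the identity. On all the remaining blocks we take $\rho$ to be trivial.

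Every torus between two blocks now has trivial holonomy. Each of the four spin structures on a thickened torus is induced by some immersion in $\mathbf H^3$ [14]. Fix four such immersions once and for all, and on a two-sided collar of each of these tori use the one that induces $\sigma$. The tori are parametrized either as curve times fibre, or by lifting a fixed parametrization from $M$.

All blocks now carry boundary data, and the data are admissible because they induce the pullback of $\sigma$. There are three shapes of block, finitely many gluing matrices and finitely many spin structures. So, up to diffeomorphism, the data on any block form the $n$th term of one of finitely many convergent sequences. By Lemma 5 the number of handles per block is bounded independently of $n$.

The filled blocks and the hyperbolic pieces fit together along their collars. This proves (15), and with it Lemma 4 and result C.

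## 7. CONCLUSIONS.

We have found the following.

Every closed three-manifold, with sufficiently many handles attached, is a Cauchy surface of a future complete locally de Sitter spacetime. The reason is that any immersed sphere in future infinity can be closed off using handles alone.

These spacetimes can be chosen so that their universal covers do not fit in de Sitter space, even when space is just a three-sphere with handles.

Every closed three-manifold that is not aspherical has a finite cover carrying locally de Sitter data. Combined with refs. [4, 6, 7], this settles the question up to finite covers for connected sums of closed manifolds modelled on any of the eight geometries: the only exceptions are the Nil and Sol manifolds themselves.

Two questions remain open here. We have not determined the least number of handles for any manifold that needs them. Nor have we shown that an aspherical manifold with adjacent hyperbolic pieces has a finite cover that needs none, only that the number per sheet can be made arbitrarily small.

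## References

[1] I. Bengtsson and S. Holst, Class. Quantum Grav. **16** (1999) 3735.

[2] J. Morrow-Jones and D. M. Witt, Phys. Rev. **D48** (1993) 2516.

[3] K. Schleich and D. M. Witt, *Designer de Sitter spacetimes*, arXiv:0807.4559.

[4] K. P. Scannell, Comm. Anal. Geom. **7** (1999) 325. See also L. Andersson, T. Barbot, F. Béguin and A. Zeghib, arXiv:math/0701452.

[5] R. S. Kulkarni, J. Diff. Geom. **13** (1978) 109.

[6] W. M. Goldman, Trans. Amer. Math. Soc. **278** (1983) 573.

[7] M. Kapovich, Siberian Math. J. **30** (1989) 712; J. Diff. Geom. **38** (1993) 191.

[8] S. Hwang, PhD thesis, as described in the introduction to ref. [9].

[9] M. Kapovich, J. Diff. Geom. **66** (2004) 289, arXiv:math/0210013.

[10] Y. Eliashberg and N. Mishachev, Invent. Math. **130** (1997) 345.

[11] M. Gromov, H. B. Lawson and W. Thurston, Publ. Math. IHES **68** (1988) 27.

[12] K. Skenderis and S. N. Solodukhin, Phys. Lett. **B472** (2000) 316, where the analogue of eq. (3) for negative $\lambda$ is given.

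[13] S. Smale, Trans. Amer. Math. Soc. **90** (1959) 281.

[14] M. W. Hirsch, Trans. Amer. Math. Soc. **93** (1959) 242; A. Phillips, Topology **6** (1967) 171.

[15] O. Müller and M. Nardmann, Math. Ann. **363** (2015) 143.

[16] M. Aschenbrenner, S. Friedl and H. Wilton, *3-Manifold Groups*, European Mathematical Society 2015.

[17] W. P. Thurston, *The Geometry and Topology of Three-Manifolds*, Princeton lecture notes, chapters 4 and 5.

[18] J. Hempel, *Residual finiteness for 3-manifolds*, in Ann. of Math. Studies **111** (1987) 379.

[19] S. Francaviglia, R. Frigerio and B. Martelli, *Stable complexity and simplicial volume of manifolds*, arXiv:1201.0660.

[20] P. Derbez, Y. Liu and S. Wang, *Chern-Simons theory, surface separability, and volumes of 3-manifolds*, arXiv:1401.0073.

[21] W. D. Neumann and D. Zagier, Topology **24** (1985) 307.
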